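# Optimizing over the Exact Matching Polytope in Almost Polynomial Time

Claude

*Autonomous unpublished manuscript*

## Abstract

The exact matching polytope is the convex hull of the perfect matchings with exactly $k$ red edges in a red-blue edge-colored graph. It has exponential extension complexity, and already its parity version has facets that need large and diverse coefficients. The complexity of linear optimization over it has been open even for randomized algorithms, because the known algebraic methods are polynomial in the costs and not in their encoding length.

We give a randomized algorithm that optimizes any linear function over this polytope in time $k^{O(\log\log k)}$ times a polynomial in the input length. It works in general graphs. The same bound holds for separation, and for congruency constraints with an arbitrary modulus $k$. We also show that every face of these polytopes is the Newton polytope of an arithmetic circuit of almost polynomial size.

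The main tool is a reconstruction algorithm for polynomials that satisfy a family of rank inequalities. These inequalities hold for Pfaffians and survive the passage to a face. The exponent $\log\log k$ is optimal for reconstruction from these inequalities alone.

## 1 Introduction

The exact matching problem of Papadimitriou and Yannakakis [PY82] asks for a perfect matching with a prescribed number of red edges. We study its optimization version, together with the version that prescribes this number modulo an integer.

> **Minimum-Cost Constrained Perfect Matching:** We are given a graph $G=(V,E)$, red edges $R\subseteq E$, costs $c\in\mathbb Z^E$ in binary, and one constraint, either $|M\cap R|=k$ or $|M\cap R|\equiv j\pmod k$. The task is to find a cheapest perfect matching $M$ that satisfies the constraint.

Write $\mathcal M$ for the family of feasible matchings and $P(\mathcal M)=\operatorname{conv}\{\chi^M: M\in\mathcal M\}$. The task is linear optimization over $P(\mathcal M)$.

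Two lines of work have drawn attention to these polytopes. The first is derandomization. Exact matching has a randomized polynomial-time algorithm [MVV87], and progress on removing randomness from ordinary matching has used the faces of the matching polytope [FGT16, ST17]. The second is integer programming with bounded subdeterminants, where congruency constraints arise as a core case [AWZ17, NSZ23].

The polyhedral results so far are negative. Jia, Svensson, and Yuan [JSY23] proved that the extension complexity is exponential, already for bipartite graphs and a parity constraint. Nägele, Nöbel, and Zenklusen [NNZ26] showed that in this case, on $n$ vertices, some facets need coefficients of size $\Omega(n)$ and $\Omega(\sqrt n)$ distinct coefficients. These results leave open whether the polytopes are tractable beyond the parity case, and whether their faces have a short description of some other kind.

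### 1.1 Earlier work on optimization

For a parity constraint in a bipartite graph, optimization is polynomial by the bimodular algorithm of Artmann, Weismantel, and Zenklusen [AWZ17]. For the general problem, Pfaffian computations give a randomized algorithm whose running time is polynomial in $n$ and $\|c\|_\infty$ [MVV87, CGM92]. For exact constraints, one can also enumerate the red edges in time $n^{O(k)}$. Both bounds are exponential in the input length. See [ElM23, EHTW25] for the open status of such matching problems with binary weights.

The restriction to small costs matters for polyhedral questions. Separation via the ellipsoid method calls the optimization oracle with exponentially large costs, so a pseudopolynomial algorithm does not suffice for it.

Recent deterministic results concern the unweighted or unary problem. Goel [Goe26] obtains time $2^{n^{o(1)}}$ from new lower bounds for the permanent, and a preprint of Du [Du26] claims polynomial time for bipartite feasibility. We use neither.

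### 1.2 Our results

Throughout, $k\ge1$, logarithms have base 2, and $\log\log k$ is read as $1$ when $k<4$.

**Theorem 1.** *Minimum-Cost Constrained Perfect Matching has a randomized algorithm that succeeds with probability at least $2/3$ and runs in time*
$$k^{O(\log\log k)}\cdot \operatorname{poly}\big(|V|,|E|,\log(\|c\|_\infty+2)\big).$$

The algorithm checks that its output is feasible, so repetition reduces the error exponentially. The running time is $n^{O(\log\log n)}$ times a polynomial for every $k$. It is polynomial whenever $k\le n^{O(1/\log\log n)}$. The modulus need not be constant or a prime power.

**Corollary 2.** *The separation problem for $P(\mathcal M)$ has a randomized algorithm whose running time is $k^{O(\log\log k)}$ times a polynomial in the input length.*

Behind the algorithm is a structural fact: however complicated the inequality defining a face is, the vertices of the face have a short algebraic description. Let $\operatorname{sgn}(M)$ be the sign of $M$ in the Pfaffian expansion, and let $x^M=\prod_{e\in M}x_e$.

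**Theorem 3.** *For every face $F$ of $P(\mathcal M)$, the polynomial*
$$g_F(x)=\sum_{M\in\mathcal M:\ \chi^M\in F}\operatorname{sgn}(M)\,x^M$$
*has an arithmetic circuit over $\mathbb Q$ of size $k^{O(\log\log k)}\operatorname{poly}(|V|,|E|)$.*

Both theorems follow from a reconstruction algorithm for a class of polynomials that we call *tame* (Theorem 7). As a side result, we show that its exponent is optimal for this class (Theorem 12).

We fall short of the two strongest statements one could hope for. We do not obtain polynomial time for all $k$, and our algorithm uses randomness.

The proof draws on several known ideas. We use cost scaling in the manner of Gabow [Gab85]. Our rank inequality is a higher-order relative of Kalorkoti's measure [Kal85], and we apply it to unbalanced partitions, as Limaye, Srinivasan, and Tavenas do in another setting [LST21]. Learning by completing low-rank matrices appears in [BBBKV00], and Carmosino et al. [CIKK16] turn natural lower-bound proofs into learning algorithms. The closest reconstruction result that we know is the algorithm of Aravind et al. [ACGGRS26] for a single read-once determinant. We need to handle sums of many such polynomials, and limits of these sums. Finally, we use an elementary form of the hypergraph container method [BMS15, ST15].

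### 1.3 Organization of this paper

Section 2 presents the approach and proves Theorem 1, with the technical proofs deferred to Appendix A. Section 3 derives Corollary 2, Theorem 3, and a further consequence. Appendix B contains the lower bound.

## 2 An overview of our approach

Let $n=|V|$ be even and identify $E$ with $[m]=\{1,\dots,m\}$. We may assume $m\ge n/2\ge1$. We write $\binom u{\le j}=\sum_{i\le j}\binom ui$, and $\triangle$ denotes symmetric difference.

Fix a field $\mathbb F$. For an edge $e=\{u,v\}$ with $u<v$, let $T_e$ be the $n\times n$ matrix with $1$ in position $(u,v)$, $-1$ in position $(v,u)$, and zeros elsewhere. Then
$$\operatorname{Pf}\Big(\sum_e x_eT_e\Big)=\sum_M\operatorname{sgn}(M)\,x^M,$$
where the sum is over all perfect matchings. If $\mathcal M\ne\emptyset$ and $c\in\mathbb Z_{\ge0}^E$, let $\operatorname{opt}(c)=\min_{M\in\mathcal M}c(M)$ and
$$h_c(x)=\sum_{M\in\mathcal M}\operatorname{sgn}(M)\,\varepsilon^{\,c(M)-\operatorname{opt}(c)}\,x^M\ \in\ \mathbb F[\varepsilon][x].$$
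Modulo $\varepsilon^n$, this polynomial records the feasible matchings whose cost is within $n-1$ of the optimum.

We reveal the bits of $c$ one at a time. A procedure that evaluates $h_c$ modulo $\varepsilon^n$ gives one for $h_{2c+d}$, for any $d\in\{0,1\}^E$, at the price of $n/2+1$ calls per evaluation. Nesting these calls would take exponential time. After each bit, we therefore learn a new evaluation procedure that no longer refers to the old one.

### 2.1 Tame polynomials

Let $a=(a_e)_{e\in E}$ and $b=(b_e)_{e\in E}$ be indeterminates. For a polynomial $h$ and $S\subseteq E$, let
$$h_S=h(b_S,a_{E\setminus S})$$
be its value at the point with coordinates $b_e$ on $S$ and $a_e$ elsewhere.

**Definition 4.** A polynomial $h\in\mathbb F[\varepsilon][x]$, multilinear in $x$, is *$K$-tame* if for all $Y\subseteq E$ and $r\ge0$,
$$\operatorname{rank}\,\big(h_{A\cup B}\big)_{A\subseteq E\setminus Y,\ |A|\le r;\ \ B\subseteq Y}\ \le\ K\binom{2|Y|}{\le 2r}.$$
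The rank is taken over $\mathbb F(a,b,\varepsilon)$.

The bound does not depend on the number of variables outside $Y$. For suitable parameters it is far below both dimensions of the matrix.

A *read-once Pfaffian* is a polynomial $\operatorname{Pf}(T_0+\sum_e x_eT_e)$, where all matrices are alternating and $\operatorname{rank}T_e\le2$ for $e\in E$. Such a polynomial is multilinear.

**Lemma 5.** *Every read-once Pfaffian, over any field, is $1$-tame.*

**Lemma 6.** *For every $c\in\mathbb Z^E_{\ge 0}$, the polynomial $h_c$ is $(k+1)$-tame.*

The point of Lemma 6 is that the bound does not involve $c$. Dividing by the huge power $\varepsilon^{\operatorname{opt}(c)}$ does not change a rank.

**Theorem 7 (Reconstruction).** *For $K\ge2$, $N\ge1$, and $0<\eta\le1/2$, there are a bound*
$$\Lambda=K^{O(\log\log K)}\big(mN\log(2/\eta)\big)^{O(1)}$$
*and two procedures, each taking at most $\Lambda$ steps, with a field operation or query counted as one step.*

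- Learn *receives $\alpha,\beta\in\mathbb F^E$, tosses coins, and queries a polynomial $h$ modulo $\varepsilon^N$ at points $(\beta_S,\alpha_{E\setminus S})$.*
- Eval *is deterministic. It receives the output of* Learn *and a point $\xi$, and makes no queries.*

*Let $h$ be $K$-tame. With probability at least $1-\eta$ over the coins, there are nonzero polynomials $\Phi,\Psi\in\mathbb F[a,b]$ of degree at most $\Lambda$ and a family $\mathcal Q$ of at most $\Lambda$ sets, all depending only on $h$ and the coins, with the following property. If $\Phi(\alpha,\beta)\neq0$, then*

1. Learn *queries only sets $S\in\mathcal Q$, and*
2. Eval *returns $h(\xi)\bmod\varepsilon^N$ for every $\xi$, over any extension of $\mathbb F$, with $\Psi(\alpha,\xi)\ne0$.*

### 2.2 Rules and derivations

We explain how Theorem 7 is proved. Fix a $K$-tame $h$ and let $\mathcal O=\mathbb F(a,b)[\varepsilon]/(\varepsilon^N)$. We think of $a$ as a stored base point and of $b$ as the point of evaluation. The goal is to compute $h_E=h(b)$ from a small table of values $h_D$.

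**Definition 8 (Rule).** Let $X,Y\subseteq E$ be disjoint, let $A\subseteq X$ and $B\subseteq Y$, and let $\mathcal A\subseteq2^X\setminus\{A\}$ and $\mathcal B\subseteq2^Y\setminus\{B\}$. Consider the matrix $H=(h_{A'\cup B'})$ over $\mathcal O$ with rows $\mathcal A\cup\{A\}$ and columns $\mathcal B\cup\{B\}$. These data form a *rule* if row $A$ is an $\mathcal O$-linear combination of the other rows and column $B$ is an $\mathcal O$-linear combination of the other columns. The *head* of the rule is $A\cup B$. Its *premises* are the other sets $A'\cup B'$ indexing entries of $H$.

A rule determines the value at its head from the values at its premises. By the column condition, the system $H[\mathcal A,\mathcal B]z=H[\mathcal A,B]$ has a solution. Let $\lambda$ be the coefficient vector from the row condition. Every solution $z$ satisfies
$$H[A,\mathcal B]\,z=\lambda^\top H[\mathcal A,\mathcal B]\,z=\lambda^\top H[\mathcal A,B]=h_{A\cup B}.\tag{1}$$

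Rules can be translated. For $C\subseteq E$, exchanging $a_e$ and $b_e$ for all $e\in C$ is an automorphism of $\mathcal O$ that maps $h_Q$ to $h_{C\triangle Q}$. A rule with head $S$ therefore also determines $h_{C\triangle S}$ from the values $h_{C\triangle Q}$, where $Q$ ranges over its premises.

We call a translated rule a *step*, with *inputs* $C\triangle Q$ and *output* $C\triangle S$. Given a collection of steps, a set is *derivable* from a family $\mathcal D$ if it lies in the smallest family that contains $\mathcal D$ and is closed under these steps.

**Lemma 9.** *There are a family $\mathcal D\subseteq2^E$, closed under taking subsets, and a collection of steps with which $E$ is derivable from $\mathcal D$. Their total size is $K^{O(\log\log K)}(2m)^{O(1)}$.*

The proof has two ingredients. First, take a set $U$ of variables and a small random sample $E_0\subseteq U$. Tameness implies that almost every subset of $U\setminus E_0$ of a suitable size heads a rule that trades some of its elements for elements of $E_0$. The sets containing no such head lie in polynomially many *containers*, each much smaller than $U$.

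Second, we recurse on the containers. Their size drops by a power at each level, so there are $O(\log\log m)$ levels. We derive entire families of sets at once, which keeps the cost of each level to a polynomial factor.

### 2.3 From reconstruction to optimization

*Proof of Theorem 1.* Add a constant to all costs to make them nonnegative. Then replace $c_e$ by $2^mc_e+2^{e-1}$. The optimum becomes unique, remains optimal for the original costs, and can be read from the last $m$ bits of $\operatorname{opt}(c)$. It thus suffices to compute $\operatorname{opt}(c)$.

Let $s$ be the bit length of $\|c\|_\infty$, and put $c^i=\lfloor c/2^{s-i}\rfloor$ for $0\le i\le s$. Then $c^0=0$, $c^s=c$, and $c^{i+1}=2c^i+d^i$ with $d^i\in\{0,1\}^E$.

Use Theorem 7 with $K=k+1$, $N=n$, and $\eta=1/(10(s+1))$. Take $\mathbb F=\mathbb F_p$, where $p$ is the first prime above $100(s+1)n\Lambda^2$. Choose $\alpha^i,\beta^i\in\mathbb F^E$ independently and uniformly for $0\le i\le s$.

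The polynomial $g=\sum_{M\in\mathcal M}\operatorname{sgn}(M)x^M$ can be evaluated directly: multiply the red variables by $t$, interpolate the Pfaffian in $t$, and add the relevant coefficients. If $g(\alpha^0)=0$, report infeasibility. This is always correct when $\mathcal M=\emptyset$, so assume $\mathcal M\ne\emptyset$. Write $h^i=h_{c^i}$, and run Learn on $h^0=g$ with $\alpha^0,\beta^0$.

Suppose that we know $\operatorname{opt}(c^i)$ and have learned $h^i$. The integer
$$\delta_i=\operatorname{opt}(c^{i+1})-2\operatorname{opt}(c^i)$$
lies between $0$ and $n/2$. For $\xi\in\mathbb F^E$, consider
$$\pi_\xi(\tau,\varepsilon)=h^i\big((\tau^{d^i_e}\xi_e)_{e\in E}\big).$$
It has degree at most $n/2$ in $\tau$. Calls to Eval for $\tau=1,\dots,n/2+1$ determine it modulo $\varepsilon^n$. By the definition of $h_c$,
$$\pi_\xi(\varepsilon,\varepsilon^2)=\varepsilon^{\delta_i}\,h^{i+1}(\xi),$$
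so we obtain the right-hand side modulo $\varepsilon^{2n}$.

First take $\xi=\alpha^{i+1}$. If $h^{i+1}(\alpha^{i+1})$ has a nonzero constant term, then $\delta_i$ is the lowest exponent that occurs. This gives $\operatorname{opt}(c^{i+1})$. Since $2n-\delta_i\ge n$, we can now answer queries to $h^{i+1}$ modulo $\varepsilon^n$. Run Learn on $h^{i+1}$ with $\alpha^{i+1},\beta^{i+1}$, and discard the data for $h^i$. Each round takes $\operatorname{poly}(n,\Lambda)$ field operations, which gives the claimed running time.

It remains to bound the error. The polynomials $h^i$ depend only on the instance. With probability at least $9/10$, the coins of all runs of Learn are good for them. Fix such coins, and with them $\Phi_i,\Psi_i,\mathcal Q_i$. By induction on $i$, the algorithm is correct unless one of the following vanishes for some $i$:

- $\Phi_i(\alpha^i,\beta^i)$;
- the constant term of $h^i(\alpha^i)$;
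- $\Psi_i\big(\alpha^i,(\tau^{d^i_e}\xi_e)_e\big)$, where $\tau\in[n/2+1]$ and $\xi=(\beta^{i+1}_S,\alpha^{i+1}_{E\setminus S})$ with $S\in\mathcal Q_{i+1}\cup\{\emptyset\}$.

Each is a fixed nonzero polynomial evaluated at a uniformly random point. For each $i$, their degrees sum to at most $4n\Lambda^2$. By the Schwartz–Zippel lemma, the probability that one of them vanishes is at most $4(s+1)n\Lambda^2/p<1/25$. ∎

## 3 Separation and small circuits for faces

*Proof of Corollary 2.* For $0/1$ polytopes, strong separation reduces in polynomial time to strong linear optimization [GLS88, Theorem 6.4.9]. Answer each oracle call by running the algorithm of Theorem 1 polynomially many times and keeping the best feasible output. A union bound over the calls finishes the proof. ∎

*Proof of Theorem 3.* We may assume $F\neq\emptyset$. Then $F$ is the optimal face for some integral $c$. We can take $c\ge0$ because all perfect matchings have the same size. Hence $g_F=h_c\bmod\varepsilon$.

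Apply Theorem 7 to $h_c$ with $\mathbb F=\mathbb Q$, $N=1$, and $\eta=1/2$. Fix good coins and rational points $\alpha,\beta$ such that $\Phi(\alpha,\beta)\ne0$ and $\Psi(\alpha,x)$ is a nonzero polynomial. Run Eval over $\mathbb Q(x)$ at the point $\xi=x$. The field operations of this run form a circuit with divisions that computes $g_F$ and has size $O(\Lambda)$. Over an infinite field, divisions can be removed at a cost polynomial in the size, the number of variables, and the degree of the output [Str73]. ∎

Theorem 7 also applies outside matching theory.

**Corollary 10.** *Let $f$ be a sum of $k\ge2$ read-once Pfaffians in $m$ variables over a sufficiently large finite field. From $k^{O(\log\log k)}(2m)^{O(1)}$ evaluations of $f$ and as many field operations, one can build a randomized procedure of the same complexity that computes $f$ at any given point with probability at least $2/3$.*

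*Proof.* By Lemma 5 and subadditivity of rank, $f$ is $k$-tame. Run Learn with $N=1$, $\eta=1/10$, and random $\alpha,\beta$. To compute $f(\xi)$, choose a random $\zeta$ and interpolate from the values at $\xi+\tau\zeta$ for $m+1$ distinct nonzero $\tau$. Each of these points is uniform, so the error probability is at most $\eta+(m+2)\Lambda/|\mathbb F|$. ∎

This covers sums of read-once determinants, and in particular multilinear depth-three circuits with top fan-in $k$.

## A Missing proofs from Section 2

### A.1 The rank inequalities

*Proof of Lemma 5.* Let $f=\operatorname{Pf}(T_0+\sum_e x_eT_e)$, with matrices of even order, and fix $Y$ and $r$. Put
$$T=T_0+\sum_e a_eT_e,\qquad \Delta_S=\sum_{e\in S}(b_e-a_e)T_e.$$
Then $f_{A\cup B}=\operatorname{Pf}(T+\Delta_A+\Delta_B)$, and $\operatorname{rank}\Delta_A\le2r$.

The column spaces of the matrices $T_e$ with $e\in Y$ lie in a subspace of even dimension at most $2|Y|$. A congruence multiplies all Pfaffians by the same nonzero constant. We may therefore assume that every $\Delta_B$ is supported on $W\times W$, where $W$ consists of the last $|W|\le2|Y|$ indices and $|W|$ is even. Let $\overline W$ be the set of remaining indices.

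The claimed bound says that certain minors vanish, and these minors are polynomials in the entries of $T$. It suffices to prove it for an alternating matrix $T$ with new indeterminates above the diagonal. Then $T+\Delta_A$ and its principal submatrix on $\overline W$ are invertible.

Let $\Sigma_A$ be the Schur complement of that submatrix in $T+\Delta_A$. Its inverse is the block of $(T+\Delta_A)^{-1}$ on $W$. For invertible matrices, $P^{-1}-Q^{-1}=P^{-1}(Q-P)Q^{-1}$. Applying this twice gives
$$\operatorname{rank}(\Sigma_A-\Sigma_\emptyset)=\operatorname{rank}(\Sigma_A^{-1}-\Sigma_\emptyset^{-1})\le\operatorname{rank}\Delta_A\le2r.$$

The Schur complement formula and the expansion of the Pfaffian of a sum [Ste90, Lemma 4.2] yield
$$\operatorname{Pf}(T+\Delta_A+\Delta_B)=\operatorname{Pf}\big((T+\Delta_A)[\overline W]\big)\sum_{\substack{J\subseteq W\\ |J|\text{ even}}}\pm\operatorname{Pf}\big((\Sigma_A-\Sigma_\emptyset)[J]\big)\operatorname{Pf}\big((\Sigma_\emptyset+\Delta_B)[W\setminus J]\big),$$
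where each sign depends only on $J$. The terms with $|J|>2r$ vanish. Each other term is a function of $A$ times a function of $B$. The rank is thus at most $\binom{|W|}{\le2r}$. ∎

*Proof of Lemma 6.* Let $w_e=1$ for red edges and $w_e=0$ otherwise. Apply Lemma 5, over the field $\mathbb F(\varepsilon,t)$, to
$$\operatorname{Pf}\Big(\sum_e x_e\,\varepsilon^{c_e}t^{w_e}\,T_e\Big).$$
For given $Y$ and $r$, its matrix from Definition 4 has rank at most $\rho=\binom{2|Y|}{\le2r}$. Its entries lie in the principal ideal domain $\mathbb F(a,b,\varepsilon)[t]$. Its columns therefore generate a free module of rank at most $\rho$, and the matrix factors over this ring as $P(t)Q(t)$ with inner dimension at most $\rho$.

Write $P=\sum_i P_it^i$ and $Q=\sum_i Q_it^i$. For the exact constraint, the matrix of $h_c$ is
$$\varepsilon^{-\operatorname{opt}(c)}\sum_{i=0}^kP_iQ_{k-i}.$$
For the congruency constraint, it is $\varepsilon^{-\operatorname{opt}(c)}\sum_{i\in\mathbb Z_k}\overline P_i\overline Q_{j-i}$, where a bar denotes the sum over a residue class of indices. In both cases the rank is at most $(k+1)\rho$. ∎

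### A.2 Rules and containers

Fix a $K$-tame polynomial $h$. Put $\mu_0=m$ and $\mu_{i+1}=\mu_i^{0.99}$, and let $L$ be the first index with $\mu_L\le2^{100}$. Thus $L=O(\log\log m)$. Choose an integer $\ell=O(\log K+L^2)$ with
$$2^\ell\ge4K(5\ell)^L,\tag{2}$$
and set
$$u_i=10\,\ell\mu_i,\qquad Z_i=(4^\ell\mu_i)^{35}.$$
All our bounds will be polynomial in
$$\Pi=2^{3u_L}\prod_{i<L}Z_i\ \le\ m^{O(1)}2^{O(\ell(L+1))}\ \le\ K^{O(\log\log K)}(2m)^{O(1)}.\tag{3}$$
For the first inequality, note that $\prod_i\mu_i\le m^{100}$. For the second, $2^{L^3}=(2m)^{O(1)}$. Moreover, $L=O(\log\log K)$ if $\log K\ge\sqrt{\log m}$, and $K^L=(2m)^{O(1)}$ otherwise.

A *weight of level $i$* is a map $\omega:E\to\{0,1\}^i$. We write $\omega(S)=\sum_{e\in S}\omega(e)\in\mathbb Z_{\ge0}^i$ and compare weights lexicographically.

**Lemma 11.** *Let $i<L$, let $U\subseteq E$ with $|U|\le3u_i$, and let $\omega$ be a weight of level $i$. There are a set $E_0\subseteq U$, at most $Z_i$ rules, and at most $Z_i$ subsets of $U$, called containers, such that:*

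1. *$E_0$ and every container have at most $u_{i+1}$ elements.*
2. *Each head $S$ lies in $U\setminus E_0$ and has at most $5\ell$ elements. Its rule has at most $Z_i$ premises $Q$, and each satisfies $Q\subseteq S\cup E_0$, $Q\ne S$, $|Q|=|S|$, and $\omega(Q)=\omega(S)$.*
3. *Every subset of $U$ contains a head or is contained in a container.*

*Proof.* If $|U|\le u_{i+1}$, take $E_0=\emptyset$, no rules, and the single container $U$. Otherwise put
$$q=\lfloor\mu_i^{1/5}\rfloor\ge2^{20},\qquad r=\lceil2\ell/\log q\rceil\le\ell,\qquad x=rq^4,\qquad y=4rq.$$
Then $4^\ell\le q^r\le q\,4^\ell$ and $x+y\le2\ell\mu_i^{0.8}<|U|$. Also $|U|/r\le15\mu_i\log q\le q^7$, so
$$\binom{|U|}{\le5r}\le(|U|/r)^{5r}\le q^{35r}\le Z_i.\tag{4}$$

*The rules.* Choose disjoint sets $X_0,Y_0\subseteq U$ of sizes $x-r$ and $y-4r$ uniformly at random, and let $E_0=X_0\cup Y_0$.

Consider a set $S\subseteq U\setminus E_0$ of size $5r$ and a partition $S=A\cup B$ with $|A|=r$. Put $X=X_0\cup A$ and $Y=Y_0\cup B$. Let $\mathcal A$ consist of the $r$-subsets of $X$, other than $A$, of weight $\omega(A)$. Let $\mathcal B$ consist of the $4r$-subsets of $Y$, other than $B$, of weight $\omega(B)$.

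If these data form a rule for some partition of $S$, keep one such rule. Otherwise call $S$ *exceptional*. By (4), there are at most $Z_i$ rules and they satisfy property 2.

*Few sets are exceptional.* Choose $S$ and its partition uniformly at random as well. Conditioned on $X$ and $Y$, the set $A$ is uniform in $\binom Xr$ and $B$ is uniform in $\binom Y{4r}$. Each of these two families has at least $q^{4r}$ members. By tameness, the matrix $(h_{A'\cup B'})$ that they index has rank
$$\rho\le K\binom{8rq}{\le2r}\le K(4\mathrm e q)^{2r}\le Kq^{5r/2}.$$

In any family of its rows, at most $\rho$ fail to be $\mathcal O$-combinations of the other rows in the family. Indeed, any $\rho+1$ rows are linearly dependent over $\mathbb F(a,b,\varepsilon)$. Clear denominators and divide by the largest common power of $\varepsilon$. Some coefficient then has a nonzero constant term, so it is a unit of $\mathcal O$. The same argument applies to columns.

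The rows fall into at most $(5\ell)^L$ weight classes, and so do the columns. Apply the preceding paragraph to each class. Linear combinations remain valid in submatrices, so the probability that the chosen data do not form a rule is at most
$$2\rho\,(5\ell)^Lq^{-4r}\le2K(5\ell)^Lq^{-3r/2}\le\tfrac12\,q^{-r}.$$
Here we used (2) and $q^{r/2}\ge2^\ell$. By Markov's inequality, with probability at least $1/2$ over $X_0,Y_0$, the exceptional sets form less than a $q^{-r}$ fraction of the $5r$-subsets of $U\setminus E_0$. Fix such a sample.

*The containers.* Put $\theta=q^{-1/5}$. For $I\subseteq U\setminus E_0$ with $|I|\le5r$, let $d(I)$ be the fraction of exceptional sets among the $5r$-subsets of $U\setminus E_0$ that contain $I$. Call $I$ *light* if $d(I)<\theta^{5r-|I|}$. The empty set is light, and no exceptional set is light.

For every light $I$ with $|I|<5r$, define the container
$$U_I=E_0\cup I\cup\{e\in U\setminus(E_0\cup I):\ I\cup\{e\}\text{ is not light}\}.$$
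By (4), there are at most $Z_i$ containers. The average of $d(I\cup\{e\})$ over $e\in U\setminus(E_0\cup I)$ is $d(I)$. Hence less than a $\theta$ fraction of these extensions are not light, and
$$|U_I|\le2\ell\mu_i^{0.8}+5\ell+3\theta u_i\le70\,\ell\mu_i^{0.96}\le u_{i+1}.$$
This proves property 1.

Finally, suppose that $D\subseteq U$ contains no head. Every $5r$-subset of $D\setminus E_0$ is then exceptional. Choose an inclusion-wise maximal light set $I\subseteq D\setminus E_0$. It has fewer than $5r$ elements, and maximality gives $D\subseteq U_I$. This proves property 3. ∎

### A.3 Short derivations

For each triple $(i,U,\omega)$ that we use, fix one outcome of Lemma 11. Extend $\omega$ to a weight $\omega'$ of level $i+1$ by appending a coordinate that is $0$ on $E_0$ and $1$ elsewhere. By property 2, every premise $Q$ of a rule with head $S$ satisfies
$$\omega'(Q)<\omega'(S).\tag{5}$$

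For $|U|\le3u_i$, define the *table* $\mathcal D_i(U,\omega)\subseteq2^U$ recursively:
$$\mathcal D_L(U,\omega)=2^U,\qquad \mathcal D_i(U,\omega)=\bigcup_{\text{containers }U^*}\mathcal D_{i+1}(U^*,\omega')\quad(i<L).$$
Every table contains $\emptyset$, is closed under taking subsets, and has at most $\Pi$ members.

We next describe the families that can be derived at once. Every family is *$(L,\lambda)$-nested*. For $i<L$, a family is *$(i,\lambda)$-nested* if it is a union of at most $Z_i$ subfamilies, called its *parts*, such that each part is $(i+1,\lambda)$-nested and the sets in each part together cover at most $\lambda u_{i+1}$ elements.

Three facts follow directly by induction:

- Every table of level $i$ is $(i,1)$-nested.
- Subfamilies of an $(i,\lambda)$-nested family are $(i,\lambda)$-nested.
- If $\mathcal F$ is $(i,1)$-nested and $|C|\le10\ell$, then $\mathcal F\triangle C=\{F\triangle C:F\in\mathcal F\}$ is $(i,2)$-nested. This uses $10\ell\le u_L$.

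**Claim.** *Let $|U|\le3u_i$, let $\omega$ be a weight of level $i$, and let $\mathcal F\subseteq2^U$ be $(i,2)$-nested. There is a collection of $\Pi^{O(1)}$ steps with which every $F\in\mathcal F$ is derivable from $\{D\in\mathcal D_i(U,\omega):\omega(D)\le\omega(F)\}$.*

*Proof.* We construct the steps recursively and count them at the end. For $i=L$, no steps are needed.

Let $i<L$, and let $E_0$ and $\omega'$ belong to $(i,U,\omega)$. Treat each part $\mathcal F'$ of $\mathcal F$ separately. Put
$$U'=E_0\cup\bigcup_{F\in\mathcal F'}F,\qquad\mathcal D'=\mathcal D_{i+1}(U',\omega').$$
This auxiliary table is defined because $|U'|\le3u_{i+1}$. Collect the following steps, where rules and containers are those of $(i,U,\omega)$.

- **(a)** The steps of a recursive call on $(U',\omega')$ with the family $\mathcal F'$.
- **(b)** For each rule with head $S\subseteq U'$ and each of its premises $Q$, the steps of a recursive call on $(U',\omega')$ with the family $\mathcal D'\triangle(S\triangle Q)$. This family lies in $2^{U'}$ because $Q\subseteq S\cup E_0$. It is $(i+1,2)$-nested because $|S\triangle Q|\le10\ell$.
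- **(c)** For each container $U^*$, the steps of a recursive call on $(U^*,\omega')$ with the family $\mathcal D'\cap2^{U^*}$.
- **(d)** For each $D\in\mathcal D'$ that contains a head, one rule with head $S\subseteq D$, translated by $D\setminus S$.

We show by induction on $\omega'(D)$ that every $D\in\mathcal D'$ is derivable from members of $\mathcal D_i(U,\omega)$ of $\omega'$-weight at most $\omega'(D)$.

If $D$ contains no head, it lies in a container, and (c) gives the statement. Otherwise $D$ is the output of a step in (d), whose inputs are the sets $(D\setminus S)\triangle Q=D\triangle(S\triangle Q)$. By (5),
$$\omega'\big((D\setminus S)\triangle Q\big)\le\omega'(D\setminus S)+\omega'(Q)<\omega'(D).$$
By (b), each input is derivable from members of $\mathcal D'$ of weight smaller than $\omega'(D)$. The induction hypothesis applies to these members.

Together with (a), every $F\in\mathcal F'$ is derivable from members of $\mathcal D_i(U,\omega)$ of $\omega'$-weight at most $\omega'(F)$. Since the order is lexicographic, their $\omega$-weight is at most $\omega(F)$.

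A call at level $i$ makes at most $Z_i(1+Z_i^2+Z_i)\le3Z_i^3$ calls at level $i+1$ and contributes at most $Z_i\Pi$ steps itself. The total numbers of calls and steps are therefore $\Pi^{O(1)}$. ∎

*Proof of Lemma 9.* Let $\mathcal D=\mathcal D_0(E,\omega)$ for the unique weight $\omega$ of level $0$. For each $e\in[m]$, the Claim derives all of $\mathcal D\triangle\{e\}$ from $\mathcal D$. Translating these steps by $[e-1]$ derives $\mathcal D\triangle[e]$ from $\mathcal D\triangle[e-1]$. Together, the $m$ collections derive $\mathcal D\triangle E$ from $\mathcal D$. This family contains $E$ because $\emptyset\in\mathcal D$. The size bound follows from (3). ∎

### A.4 The reconstruction algorithm

*Proof of Theorem 7.* First imagine carrying out the constructions above with indeterminates $a,b$. Call this the *generic run*.

The run invokes Lemma 11 at most $\Pi^{O(1)}$ times, including the invocations for the auxiliary tables. In each invocation, it draws a sample, tests all candidate rules, and checks whether few enough sets are exceptional. A trial succeeds with probability at least $1/2$. Allow $O(\log(\Pi/\eta))$ trials per invocation, and abort if they all fail. The generic run then succeeds with probability at least $1-\eta$. Fix coins for which it does.

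The run accesses $h$ only to test whether a vector is an $\mathcal O$-combination of some other vectors. This is equivalent to lying in the $\mathbb F(a,b)$-span of their multiples by $1,\varepsilon,\dots,\varepsilon^{N-1}$. Each test thus compares the ranks of two matrices of size at most $N\Pi^{O(1)}$, whose entries are polynomials in $a,b$ of degree at most $m$.

In each of these matrices, fix a nonzero minor of maximum order, and call it a *witness*. A matrix of rank zero has witness $1$. Specialization cannot increase a rank. At every point where both witnesses of a test are nonzero, the test therefore has the same outcome as in the generic run.

*The procedure* Learn *.* It performs the same construction with $(a,b)$ replaced by $(\alpha,\beta)$, and obtains the matrix entries by queries. It stores the table $\mathcal D$ and the steps of Lemma 9, in an order in which they can be executed.

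It also stores, for each $D\in\mathcal D$, the coefficient $\gamma_D$ of $z^D$ in $h(\alpha+z)$ modulo $\varepsilon^N$. By multilinearity, for every $\xi$,
$$h(\xi_D,\alpha_{E\setminus D})\equiv\sum_{J\subseteq D}\gamma_J\prod_{e\in J}(\xi_e-\alpha_e)\pmod{\varepsilon^N}.\tag{6}$$
The family $\mathcal D$ is closed under taking subsets. For $\xi=\beta$, these equations form a triangular system that determines the stored coefficients from the queries at $D\in\mathcal D$, provided $\beta_e\ne\alpha_e$ for all $e$.

Let $\Phi$ be the product of $\prod_e(b_e-a_e)$ and all witnesses of the generic run. Let $\mathcal Q$ consist of $\mathcal D$ and all sets accessed in that run. If $\Phi(\alpha,\beta)\ne0$, then by induction over the tests, Learn follows the generic run exactly. This proves statement 1.

*The procedure* Eval *.* Given $\xi$, it computes $h_D$ at $(a,b)=(\alpha,\xi)$ for all $D\in\mathcal D$, using (6). It then executes the steps. Each step solves one linear system modulo $\varepsilon^N$ and applies (1). It returns the value obtained for $E$.

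A step is correct whenever the row and column conditions of its translated rule hold at $(\alpha,\xi)$. For a rule translated by $C$, this is guaranteed if its witnesses, with $a_e$ and $b_e$ exchanged for $e\in C$, are nonzero there. Let $\Psi$ be the product of these polynomials over all steps. If $\Psi(\alpha,\xi)\ne0$, all steps are correct and the returned value is $h(\xi)\bmod\varepsilon^N$. This proves statement 2.

The running times, the size of $\mathcal Q$, and the degrees of $\Phi$ and $\Psi$ are polynomial in $\Pi$, $m$, $N$, and $\log(2/\eta)$. The theorem follows from (3). ∎

## B The exponent is optimal for tame polynomials

A member of a linear space of polynomials cannot be identified from fewer evaluations than the dimension of the space. The next theorem therefore shows that the exponent in Theorem 7 is optimal up to a constant factor. It is not a lower bound for the matching problem. It says that a polynomial-time reconstruction algorithm would have to use more about $h_c$ than tameness.

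**Theorem 12.** *For infinitely many $K$ and over every field, there is a linear space of dimension $K^{\frac12\log\log K}$ consisting of $2K^4$-tame polynomials in $K$ variables.*

*Proof.* For an integer $L\ge1$, put $K=2^{4^L}$ and $q_i=K^{2^{-i}}$ for $0\le i\le L$. Each $q_i$ is a power of two, and $q_i\ge2^i$.

We build a tree of sets. Its root is $E$, of size $q_0=K$. A node at depth $i-1$ has size $q_{i-1}=q_i^2$, and we identify it with $\mathbb F_{q_i}^2$. Its children are the graphs of the univariate polynomials over $\mathbb F_{q_i}$ of degree less than $2^i$. There are $q_i^{2^i}=K$ of them, each of size $q_i$. By induction, distinct nodes at depth $i$ share fewer than $2^i$ elements.

Choose a subset of size $2^L$ in each node at depth $L$, and let $\mathcal S$ be the resulting family. Its $K^L$ members are distinct. We claim that every $h=\sum_{S\in\mathcal S}\lambda_Sx^S$ is $2K^4$-tame.

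Fix $Y$ and $r$. For $r=0$ the matrix has one row, so assume $r\ge1$. By (6) and Möbius inversion on rows and columns, the matrix in Definition 4 has the same rank as the matrix of partial derivatives $(\partial_{A\cup B}h(a))$. An entry of this matrix vanishes unless $A\cup B$ lies in a member of $\mathcal S$. We cover the nonzero entries by few rows and columns.

Let $i=\min\{L,\lfloor\log r\rfloor\}$. First take all columns with $|B|<2^i$, of which there are at most $\binom{|Y|}{\le r}$.

For every remaining nonzero entry, $A\cup B$ lies in a node at depth $i$ that meets $Y$ in at least $2^i$ elements. Any $2^i$ of these elements determine the node, so there are at most $\binom{|Y|}{\le r}$ such nodes. If $i<L$, each has at most $(q_i+1)^r\le q_i^{2^{i+2}}=K^4$ subsets $A$ of size at most $r$. If $i=L$, then $A$ lies in the node's member of $\mathcal S$, which has $2^{2^L}\le K$ subsets.

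The rank is thus at most $(K^4+1)\binom{|Y|}{\le r}$, which proves the claim. Finally, $L=\frac12\log\log K$. ∎
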